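\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ent}{\operatorname H}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\lsec}{\lambda_{\mathrm{sec}}}
\newcommand{\step}[1]{\par\medskip\noindent\emph{#1}}

\title{Entropic continuity of the whole Lyapunov spectrum}
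\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For a generic $C^\infty$ diffeomorphism in any dimension, we prove that each
Lyapunov exponent is entropically continuous at every invariant measure whose
ergodic components have positive entropy. No entropy gap, hyperbolicity or
domination is assumed. For an arbitrary $C^\infty$ diffeomorphism, continuity
of the sum of the positive exponents was known when the entropy exceeds the
second-largest exterior growth rate. In that range we show that an individual
exponent can jump only if some slowly growing plane field is smooth along
unstable manifolds, and that for a fixed map no exponent jumps at maximal
entropy. Two examples show that the entropy gap alone does not control the
individual exponents.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Entropy and individual Lyapunov exponents}

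Entropy and Lyapunov exponents are both discontinuous functions of a smooth
system and its invariant measure, but their discontinuities are related. We
ask whether convergence of the entropy forces convergence of every exponent.

Let $M$ be a closed Riemannian manifold of dimension $d\ge2$. For
$f\in\Diff^\infty(M)$ and an invariant probability $\mu$, let
$\chi_1(x,f)\ge\dots\ge\chi_d(x,f)$ be the Lyapunov exponents, and put
\[
 \chi_i(\mu,f)=\int\chi_i(x,f)\,d\mu,\qquad
 S_q=\chi_1+\dots+\chi_q,\qquad
 S^+(\mu,f)=\int\sum_i\chi_i(x,f)^+d\mu .
\]
We say that $(f_n,\nu_n)\to(f,\mu)$ \emph{entropically} if $f_n\to f$ in
$C^\infty$, each $\nu_n$ is $f_n$-invariant, $\nu_n\to\mu$ weakly, and
$h_{\nu_n}(f_n)\to h_\mu(f)$.

On surfaces, Buzzi, Crovisier and Sarig \cite{BCSLyap} proved that both
exponents converge along such a sequence of ergodic measures when the limit is
ergodic with positive entropy. Burguet \cite{Burguet} treated finite
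smoothness. In higher dimension the closest result is \cite{E}. Put
$\lambda_q(f)=\lim\frac1n\log\|\wedge^qdf^n\|_\infty$, and let $\lsec(f)$ be
the second largest of $\lambda_0(f)=0,\lambda_1(f),\dots,\lambda_{d-1}(f)$.
Theorem~A of \cite{E} states that $S^+(\nu_n,f_n)\to S^+(\mu,f)$ provided
\begin{equation}\label{eq:gap}
 h_\rho(f)>\lsec(f)\quad\text{for almost every ergodic component $\rho$ of $\mu$},
\end{equation}
and \cite{E} deduces strong positive recurrence (SPR) in the sense of
\cite{SPR}. Delplanque and Li \cite{DL} have a result of the same kind for the
Jacobian of expanding measures of endomorphisms.

These theorems control one sum of exponents. The individual exponents raise
the additional difficulties of products of noncommuting matrices
\cite{Kifer,FK}. Even over uniformly hyperbolic maps, the related large
deviation estimates of Gou\"ezel and Stoyanov \cite{GS} require assumptions on
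the cocycle, such as invariant holonomies.

\subsection{Main results}

Our first theorem extends the surface theorem, with its original entropy
hypothesis, to generic maps in all dimensions.

\begin{mainthm}[Generic continuity of the spectrum]\label{thm:A}
There is a dense $G_\delta$ set $\mathcal R\subset\Diff^\infty(M)$ with the
following property. Let $f\in\mathcal R$, let $(f_n,\nu_n)\to(f,\mu)$
entropically, and assume that almost every ergodic component of $\mu$ has
positive entropy. Then
\[
 \chi_i(\nu_n,f_n)\longrightarrow\chi_i(\mu,f)\quad(1\le i\le d),
 \qquad S^+(\nu_n,f_n)\longrightarrow S^+(\mu,f).
\]
\end{mainthm}

The same set $\mathcal R$ serves for all measures, and the maps $f_n$ need not
belong to it. The components of $\mu$ may have zero exponents and different
unstable dimensions.

The next two theorems concern \emph{every} map with an entropy gap.

\begin{definition}
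An ergodic measure $\rho$ \emph{has a smooth slow $q$-plane field} if there is
a set $Y$ of full measure with the following property. Each $x\in Y$ has a
neighborhood $U$ in $W^u(x)$ carrying a $C^\infty$ field of $q$-planes
$G(y)\subset T_yM$ such that, for all $y\in U\cap Y$, the plane $G(y)$ contains
or is contained in $E^u(y)$, and
\[
 \lim_{N\to\infty}\tfrac1N\log\|\wedge^q(df^N|_{G(y)})\|<S_q(\rho,f).
\]
\end{definition}

\begin{mainthm}[The obstruction to continuity]\label{thm:B}
Let $(f_n,\nu_n)\to(f,\mu)$ entropically, assume \eqref{eq:gap}, and let
$1\le q<d$. If almost every ergodic component of $\mu$ has no smooth slow
$q$-plane field, then $S_q(\nu_n,f_n)\to S_q(\mu,f)$.
\end{mainthm}

When $q$ is the unstable dimension no such field exists, and we recover
\cite[Theorem~A]{E}. When $\mu$ is ergodic with two positive exponents,
$\chi_1$ converges unless the weak unstable Oseledets line is smooth along
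unstable manifolds. Theorem~\ref{thm:B} is an analogue of the
Furstenberg--Kifer criterion \cite{FK}. At maximal entropy the obstruction is
harmless for a fixed map.

\begin{mainthm}[The spectrum at maximal entropy]\label{thm:C}
Let $f\in\Diff^\infty(M)$ satisfy $\htop(f)>\lsec(f)$. If $\nu_n$ are
$f$-invariant, $\nu_n\to\mu$ and $h_{\nu_n}(f)\to\htop(f)$, then
$\chi_i(\nu_n,f)\to\chi_i(\mu,f)$ for every $i$.
\end{mainthm}

\subsection{Sharpness of the hypotheses}

One might hope that \eqref{eq:gap} alone makes every exponent converge. This
is false. In Theorem~\ref{thm:C} one can neither lower the entropy nor let the
map vary.

\begin{proposition}[A jump below maximal entropy]\label{prop:ex1}
There are $f\in\Diff^\infty(\mathbb T^4)$ and ergodic measures $\nu_n\to\mu$
with $h_{\nu_n}(f)=h_\mu(f)>\lsec(f)$ and
$\chi_1(\nu_n,f)=\chi_1(\mu,f)-\log2$.
\end{proposition}

\begin{proposition}[A jump along maximal measures]\label{prop:ex2}
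There are $F_n\to F$ in $\Diff^\infty(\mathbb T^4\times S^2)$ with
$\htop(F)>\lsec(F)$, and measures of maximal entropy $\mu_n$ of $F_n$ and $\mu$
of $F$, such that $(F_n,\mu_n)\to(F,\mu)$ entropically and
$\chi_1(\mu_n,F_n)=\chi_1(\mu,F)-\log2$.
\end{proposition}

In particular, genericity is needed in Theorem~\ref{thm:A}. So is positive
entropy: in the Newhouse domain of a dissipative saddle, a generic map has
sinks whose orbit measures converge to that of the saddle (see the
construction in \cite{PT}).

\bigskip
\noindent{\bf Strategy and organization.}
Section~\ref{sec:prelim} introduces \emph{thick} measures, for which critical
values of smooth maps into an unstable manifold carry less than the full
entropy. In Section~\ref{sec:charts} we pass to a limit of Yomdin charts. At a
thick measure the limit charts are submersions, and their Jacobians give
continuity of $S^+$. Limits of reparametrized disks were used by Ben Ovadia and
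Burguet \cite{BOB} to construct generalized $u$-Gibbs measures.

Section~\ref{sec:generic} shows that, for generic $f$, all measures of positive
entropy on the \emph{flag bundle} are thick. Continuity of $S^+$ on that bundle
gives Theorem~\ref{thm:A}. The perturbation argument uses discretization and
interpolation in the spirit of Kaloshin and Hunt \cite{KH}.

Section~\ref{sec:invariance} proves Theorem~\ref{thm:B} through an invariance
principle. As in \cite{Ledrappier,AV,TY}, it comes from the equality case of an
entropy inequality. Section~\ref{sec:mme} combines it with the coding of
\cite{SPR} to prove Theorem~\ref{thm:C}. The examples, which realize Kifer's
mechanism \cite{Kifer} smoothly, are in Section~\ref{sec:examples}.

\section{Ergodic and geometric preliminaries}\label{sec:prelim}

In this section and the next, $g$ is a $C^\infty$ diffeomorphism of a closed
manifold $X$ of dimension $D$, and $\mu$ is a $g$-invariant probability. We
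write $I=[0,1]$ and
$B_n(x,a)=\{y:d(g^iy,g^ix)<a\text{ for }0\le i<n\}$.

\subsection{Reduction to ergodic sequences}

By subadditivity, $S_q$ and $S^+$ are upper semicontinuous in the pair (map,
measure). In the $C^\infty$ topology so is the entropy \cite{Yomdin,Newhouse}.
The following reduction is the argument of \cite[\S5.4]{E}.

\begin{lemma}[Ergodic sequences suffice]\label{lem:ergodic}
It suffices to prove Theorems~\ref{thm:A}--\ref{thm:C} for ergodic $\nu_n$.
\end{lemma}

\begin{proof}
Let $\Phi$ be $S_q$ or $S^+$. Push the ergodic decomposition of $\nu_n$ forward
by $\rho\mapsto(\rho,h_\rho(f_n),\Phi(\rho,f_n))$, and let $\Gamma$ be a limit
of these laws. Each $(\rho,h,s)$ in the support of $\Gamma$ is a limit of such
triples of ergodic measures, so $h\le h_\rho(f)$. Both sides have
$\Gamma$-integral $h_\mu(f)$, so equality holds almost everywhere. Since
$\int\rho\,d\Gamma=\mu$, almost every $\rho$ inherits the hypothesis on the
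ergodic components of $\mu$. In Theorem~\ref{thm:C} that hypothesis is maximal
entropy. The ergodic case gives $s=\Phi(\rho,f)$ almost everywhere, and we
integrate.
\end{proof}

\subsection{Estimates along typical orbits}

For $\mu$-typical $x$, let $\rho_x$ be its ergodic component, $h(x)$ the entropy
of $\rho_x$, $k=k(x)$ the number of positive exponents, $\chi^u(x)$ the least of
them, and $S^+(x)$ their sum. Backward averages determine $\rho_x$, so these
objects are the same at all typical points of an unstable manifold.

The following hold for almost every $x$ with $h(x)>0$, all
$a,\beta,\delta>0$, all $0<\chi<\chi^u(x)$, and all large $n$.
\begin{enumerate}[label=(P\arabic*),leftmargin=11mm]
\item $B_n(x,a)$ has volume at least $e^{-n(S^+(x)+\delta)}$.
\item If $e^{-\chi n}\le\eta\le e^{-\chi n/2}$, then $B_n(x,e^{-\beta n})$
contains at most $\eta^{k-D}$ points at mutual distances $>\eta$.
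\item If $K$ is a fixed compact neighborhood of $x$ in $W^u(x)$, then
$K\cap B_n(x,e^{-\beta n})$ has leaf diameter at most $e^{-\chi n}$ and leaf
volume at least $e^{-n(S^+(x)+k\beta+\delta)}$.
\item If $\beta$ is small in terms of $\rho_x$ and $\delta$, then
$\rho_x(B_n(x,e^{-\beta n}))\ge e^{-n(h(x)+\delta)}$.
\item $d(g^ix,x)\ge20e^{-\sqrt n}$ for $0<|i|\le n$.
\end{enumerate}

The first three are standard consequences of Lyapunov charts \cite{BP}, tempered
at a rate much smaller than $\beta$, $\delta$ and $\chi^u(x)-\chi$. If the
difference of two points of $B_n(x,e^{-\beta n})$ lies in the unstable cone, it
is expanded at every step, so it is $o(e^{-\chi n})$. This gives the diameter
bound in (P3). It also shows that $\eta$-separated points have
$C^{-1}\eta$-separated center-stable coordinates. These coordinates lie in a
ball of radius $Ce^{-\beta n}$, and $D-k\ge1$ by Ruelle's inequality for
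$g^{-1}$, so (P2) follows. The graph transform gives the volume bound in (P3),
both for $K$ and for all disks parallel to $E^u$ passing within $e^{-2\beta n}$
of $x$. Fubini's theorem with small $\beta$ then gives (P1).

Property (P4) is the neutralized entropy formula of Ben Ovadia and Rodriguez
Hertz \cite{BORH}. For (P5), the first return time of $x$ to $B_m(x,a)$ grows
exponentially in $m$ when $a$ is small \cite{DW,Varandas}. This Bowen ball
contains $B(x,20e^{-\sqrt n})$ for some $m\asymp\sqrt n$. Apply this to $g$ and
to $g^{-1}$.

\subsection{Entropy of subsets and projective extensions}

For an infinite set $\cN\subset\mathbb N$ and $Z\subset X$, put
\[
 \bar h_\cN(Z)=\lim_{a\to0}\limsup_{n\in\cN}\tfrac1n
 \log\max\{\#E:E\subset Z\text{ is $(n,a)$-separated}\}.
\]
We write $h_\cN(Z)\le b$ if $Z$ is a countable union of sets with
$\bar h_\cN\le b$.

We call $g$ a \emph{projective extension} of $g_0:X_0\to X_0$ if
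$\pi:X\to X_0$ is the bundle of flags of some type in a smooth vector bundle,
and $g$ is induced by a smooth vector bundle automorphism over $g_0$. The case
$\pi=\mathrm{id}$ is allowed.

\begin{lemma}[Fibers carry no entropy]\label{lem:fiber}
For a projective extension, $\bar h_\cN(Z)=\bar h_\cN(\pi Z)$ for every
$Z\subset X$, and $h_\mu(g)=h_{\pi_*\mu}(g_0)$.
\end{lemma}

\begin{proof}
Embed the fibers equivariantly in projective spaces of dimension $e$, and cut
each of these by boundedly many hyperplanes into cells of diameter $<a$. The
preimages of the hyperplanes during $N$ steps cut a fiber into $O(N^e)$ cells.
Thus each fiber is covered by $CN^e$ balls $B_N(\cdot,a)$. By compactness, so is
the preimage of each ball of some small radius $a'$. Concatenation covers
$\pi^{-1}B_n(x,a')$ by $(CN^e)^{n/N+1}$ balls $B_n(\cdot,2a)$. Letting
$N\to\infty$ gives the first equality. Katok's entropy formula then gives the
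second.
\end{proof}

\subsection{Critical values and thick measures}

A point $u\in I^j$ is \emph{critical} for $\varphi:I^j\to W$ if the restriction
of $\varphi$ to the open face containing $u$ is not a submersion at $u$. Let
$\operatorname{CV}(\varphi)$ be the set of critical values. A family of
hypersurfaces of $W$ is \emph{$C^s$-bounded} if, in a fixed chart, they are
graphs over coordinate hyperplanes of functions with uniformly bounded $C^s$
norms.

\begin{lemma}[Critical values lie near few hypersurfaces]\label{lem:sard}
Given $j,s$ and $\alpha>0$, there is $r$ with the following property. If
$\varphi:I^j\to W$ is $C^r$ and $\dim W\ge1$, then $\operatorname{CV}(\varphi)$
is a countable union of relatively compact sets $Z$, each with a $C^s$-bounded
family of hypersurfaces such that, for all small $\delta$, the set $Z$ lies in
the $\delta$-neighborhood of at most $\delta^{-\alpha}$ of them.
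\end{lemma}

\begin{proof}
We follow the usual proof of Sard's theorem. Working on one open face, assume
that $\varphi$ maps an open subset of $\mathbb R^j$ to $\mathbb R^k$. Fix an
integer $b>j/\alpha$. We claim that, for large $r$, the critical set is a
countable union of bounded sets $E$ on which
\[
 \dist(\varphi(u'),\mathcal H_u)\le C|u'-u|^b\qquad(u,u'\in E),
\]
where $(\mathcal H_u)_{u\in E}$ is a $C^s$-bounded family. Covering $E$ by
$O(\delta^{-j/b})$ balls then proves the lemma.

We argue by induction on $j$, with $b$ fixed; the case $j=0$ is trivial. Let
$d\varphi(u)$ have rank $i<k$. Suppose that some $(i+1)$-minor of $d\varphi$ has
a nonzero derivative of order at most $b$ at $u$. Then $u$ is a regular zero of
a derivative of that minor of order less than $b$. All such points lie on
countably many $C^{r-b}$ hypersurfaces, and we apply the induction hypothesis to
the restrictions of $\varphi$.

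Otherwise all $(i+1)$-minors are $O(|u'-u|^b)$. Take $i$ components of $\varphi$
as coordinates near $u=(v_0,w_0)$, so that $\varphi(v,w)=(v,\phi(v,w))$. The
entries of $\partial_w\phi$ are minors in these coordinates, so
$\phi(v,w)-\phi(v,w_0)=O(|u'-u|^b)$ for $u'=(v,w)$. The graph of
$\phi(\cdot,w_0)$ lies in a hypersurface $\mathcal H_u$. Sort the points $u$
according to the constants and neighborhood sizes involved.
\end{proof}

\begin{definition}[Thick measures]
The measure $\mu$ is \emph{thick} if there are an infinite set $\cN$ and a set
$Y$ of full measure with the following property. For all $x\in Y$ and $j\ge1$,
there are $0<c\le h(x)$ and $r$ such that
\[
 h_\cN\bigl(Y\cap\operatorname{CV}(\varphi)\bigr)\le h(x)-c
 \quad\text{for every $C^r$ map }\varphi:I^j\to W^u(x).
\]
\end{definition}

\begin{lemma}[An entropy gap implies thickness]\label{lem:gapthick}
If $h(x)>S^+(x)-\chi^u(x)$ and $k(x)\ge1$ almost everywhere, then $\mu$ is thick.
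\end{lemma}

\begin{proof}
Let $\cN=\mathbb N$ and let $Y$ be the set of typical points. Given $x\in Y$,
choose $\chi<\chi^u(x)$ and $\alpha,\beta,\delta>0$ with
$b:=S^+(x)+k\beta+\delta-(1-\alpha)\chi<h(x)$. Let $Z$ come from
Lemma~\ref{lem:sard} with $s=1$. After a countable subdivision, (P3) holds on
$Z\cap Y$ with a common $K$ and for all $n\ge n_0$. As $y$ ranges over an
$(n,a)$-separated subset of $Z\cap Y$, the sets $K\cap B_n(y,e^{-\beta n})$ are
disjoint for large $n$. They lie within $2e^{-\chi n}$ of $e^{\alpha\chi n}$
hypersurfaces, hence in a set of leaf volume $O(e^{-(1-\alpha)\chi n})$. So
there are $O(e^{bn})$ of them.
\end{proof}

\section{Limits of Yomdin charts}\label{sec:charts}

We follow a random point of a disk together with the chart that contains it,
and observe both at a random time.

\subsection{The stationary process of charts}

Embed $X$ in a Euclidean space and put
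$\|\psi\|_r=\max_{1\le i\le r}\|d^i\psi\|_\infty$. We use the following form of
the reparametrization lemma \cite{Yomdin,Gromov,Buzzi}.

\begin{lemma}[Yomdin--Gromov]\label{lem:yomdin}
There is $C_r=C(r,j,X)$ such that every $C^r$-bounded family of maps $G:X\to X$
admits $\eps>0$ with the following property. If $\psi:I^j\to X$ has
$\|\psi\|_r\le\eps$ and $Q\subset X$ has diameter at most $\eps$, then
$(G\psi)^{-1}Q$ is covered by the images of at most
$C_r(1+\|dG\|_\infty)^{j/r}$ maps $\theta:I^j\to I^j$ with
$\|\theta\|_r\le\frac12$ and $\|G\psi\theta\|_r\le\eps$.
\end{lemma}

\begin{definition}
An \emph{approximating sequence} for $(g,\mu)$ consists of diffeomorphisms
$g_n\to g$ in $C^\infty$, smooth embeddings $\sigma_n:I^j\to X$, probabilities
$\zeta_n$ on $I^j$, integers $T_n\to\infty$ and numbers $a_n\in(0,1)$ such that:
\begin{enumerate}[label=(Z\arabic*),leftmargin=11mm]
\item $T_n^{-1}\sum_{t<T_n}(g_n^t\sigma_n)_*\zeta_n\to\mu$;
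\item $\zeta_n(E)\le e^{-T_n(h_\mu(g)-o(1))}$, uniformly over the sets $E$ such
that, for all $t<T_n$, the set $g_n^t\sigma_n(E)$ has diameter $<a_n$ in the
intrinsic metric of the disk $g_n^t\sigma_n(I^j)$;
\item $\log a_n=o(T_n)$, and $\log^+\|\sigma_n\|_r=o(T_n)$ for every $r$.
\end{enumerate}
\end{definition}

In applications $T_n$ is chosen last and may be arbitrarily large, which
ensures (Z3).

Fix such a sequence and $r\in\{2,4,8,\dots\}$. For a large $p=p(r)$,
Lemma~\ref{lem:yomdin} applied to the maps $g_n^p$ gives lists of at most
$e^{Cp/r}$ reparametrizations, with $C$ independent of $r$. Let $\cQ$ be a
finite partition of diameter $<\eps$ with $\mu(\partial\cQ)=0$, and write
$\cQ^N=\bigvee_{i=1}^Ng^{-i}\cQ$.

For $u\in I^j$ and $t\ge0$, put $x_t=g_n^t\sigma_n(u)$. Cut $I^j$ into
$e^{o(T_n)}$ subcubes whose affine parametrizations $\theta_0$ satisfy
$\|\sigma_n\theta_0\|_r\le\eps$. Choose one containing $u$, write
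$u=\theta_0(u_0)$, and put $\psi_0=\sigma_n\theta_0$. Define inductively
\begin{equation}\label{eq:recursion}
 \psi_t=g_n\circ\psi_{t-1}\circ\theta_t,\qquad u_{t-1}=\theta_t(u_t),
 \qquad\text{so that }x_t=\psi_t(u_t).
\end{equation}
Here $\theta_t=\mathrm{id}$ if $p\nmid t$. If $p\mid t$, then $\theta_t$ is the
first map in the list for $(\psi_{t-p},\cQ(x_t))$ whose image contains
$u_{t-1}$, and $u_t$ is chosen measurably. Let $w_t$ be the word recording
$\theta_0$, the atoms $\cQ(x_1),\dots,\cQ(x_t)$, and the positions in the lists
used up to time $t$. It determines $(\psi_i,\theta_i)_{i\le t}$.

We have $\|\psi_t\|_r\le K$ for some $K=K(r)$. The triples
$(\psi_t,\theta_t,u_t)$ therefore stay in a compact set for the $C^{r-1}$
topology. Choose $u$ with law $\zeta_n$ and $t$ uniformly in $[0,T_n)$, and shift
time $t$ to the origin, filling the undefined coordinates with a constant. Along
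a subsequence, the resulting laws converge, jointly for all $r$, to a stationary
process $(\psi_t,\theta_t,u_t)_{t\in\mathbb Z}$. It satisfies
\eqref{eq:recursion} with $g$ in place of $g_n$. The orbit $x_t=\psi_t(u_t)$
does not depend on $r$, and $x_0$ has law $\mu$. Put $\Psi=(\psi_t)_{t\le0}$. We
regard a partition of $X$ as a random variable by evaluating it at $x_0$.

\begin{proposition}[Properties of the limit charts]\label{prop:limit}
\leavevmode
\begin{enumerate}[label=\textnormal{(\roman*)},leftmargin=10mm]
\item Almost surely, $\psi_0$ is a $C^{r-1}$ map into $W^u(x_0)$.
\item $\Ent(\cQ^N\mid\Psi)\ge N(h_\mu(g)-C/r)-Cp$ for every $N$.
\item If $\zeta_n$ has density at most $e^{T_n(b+o(1))}$, then
$\EE\bigl[-\log|\det d\theta_0(u_0)|\bigr]\le h_\mu(g)+b+C/r$.
\end{enumerate}
\end{proposition}

\begin{proof}
The map $g^{-m}\psi_0=\psi_{-m}\theta_{-m+1}\cdots\theta_0$ is
$K2^{-\lfloor m/p\rfloor}$-Lipschitz. For large $m$ its image therefore lies in
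the local unstable manifold of $x_{-m}$. This proves (i).

Write $T=T_n$ and $\Theta=\theta_0\cdots\theta_T$. The points with a given word
$w_T$ lie in $\Theta(I^j)$, and $g_n^t\sigma_n\Theta$ is $K$-Lipschitz for
$t\le T$. Cutting $I^j$ into $O((K/a_n)^j)$ cubes and using (Z2) and (Z3), we
obtain
\[
 \Ent(w_T)\ge T(h_\mu(g)-o(1)).
\]
For fixed $N$ we have $\Ent(w_N)=o(T)$, and hence
\[
 \frac1T\sum_{t<T}\Ent(w_{t+N}\mid w_t)
 \ge\frac NT\bigl(\Ent(w_T)-\Ent(w_N)\bigr)\ge Nh_\mu(g)-o(1).
\]
The list positions account for at most $(N/p+1)Cp/r$ of this. The past charts
are a function of $(t,w_t)$. So, up to $o(1)$, the bound in (ii) holds for the
$n$th law with $\Psi$ replaced by any finite partition of the space of pasts.
Take partitions whose boundaries are null for the limit law, let $n\to\infty$,
and refine. This proves (ii).

For (iii), the law of $(w_T,u_T)$ has density at most
$e^{T(b+o(1))}|\det d\Theta(u_T)|$ with respect to counting measure times
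Lebesgue measure. Writing $P(w)$ for the probability of the word $w$, we get
\[
 \EE\bigl[P(w_T)/|\det d\Theta(u_T)|\bigr]\le e^{T(b+o(1))}.
\]
By Jensen's inequality,
\[
 \sum_{t\le T}\EE\bigl[-\log|\det d\theta_t(u_t)|\bigr]
 \le\Ent(w_T)+T(b+o(1)).
\]
The block estimate from Misiurewicz's proof of the variational principle,
together with (Z1) and $\mu(\partial\cQ)=0$, gives
$\Ent(w_T)\le T(h_\mu(g)+C/r+o(1))$. Finally, $-\log|\det d\theta(u)|$ is
continuous with values in $[0,\infty]$, so the bound passes to the limit.
\end{proof}

\subsection{Nondegeneracy of the limit charts}

\begin{proposition}[Limit charts are submersions]\label{prop:submersion}
Suppose that $g$ is a projective extension with projection $\pi$, and that
$\pi_*\mu$ is thick. Let $\Omega_r$ be the event that $u_0$ is not critical for
$\pi\psi_0:I^j\to W^u(\pi x_0)$. Then $\PP(\Omega_r)\to1$ as $r\to\infty$.
\end{proposition}

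\begin{proof}
Let $\cN$ and $Y$ come from thickness, let $m$ be the conditional law of $x_0$
given $\Psi$, and put $h=h(x_0)$. Almost surely, $m$ is carried by typical
points of one unstable manifold. These points have the same ergodic component
$\rho$, and $\rho(\partial\cQ)=0$. By the Shannon--McMillan--Breiman theorem,
for each $\delta>0$ and large $N$, at most $e^{N(h+\delta)}$ atoms of $\cQ^N$
cover a set of $m$-measure $1-\delta$. Thus
\[
 \Delta_r:=h-\limsup_{N\in\cN}\tfrac1N\Ent_m(\cQ^N)\ge0 .
\]
Proposition~\ref{prop:limit}(ii) and Fatou's lemma give $\EE\Delta_r\le C/r$.
Since $r$ runs over powers of two, $\Delta_r\to0$ almost surely.

Let $c$ be the thickness constant at $\pi x_0$, and put
$Z=\pi^{-1}(Y\cap\operatorname{CV}(\pi\psi_0))$. For large $r$,
Lemma~\ref{lem:fiber} gives $h_\cN(Z)\le h-c$. Discard a set of small
$m$-measure so that the rest of $Z$ has $\bar h_\cN\le h-c$ and consists of
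uniformly $\rho$-generic points. Such points rarely come near $\partial\cQ$.
Those in one Bowen ball of small radius therefore lie in at most $e^{\delta N}$
atoms of $\cQ^N$. Hence the rest of $Z$ meets at most $e^{N(h-c+2\delta)}$ atoms
for large $N\in\cN$. Splitting the entropy between $Z$ and its complement gives
\[
 \Delta_r\ge c\,m(Z)\ge c\,\PP(\Omega_r^c\mid\Psi).
\]
Dominated convergence finishes the proof.
\end{proof}

\begin{theorem}[Continuity of $S^+$ at thick measures]\label{thm:thick}
If $(g_n,\nu_n)\to(g,\mu)$ entropically, the $\nu_n$ are ergodic and $\mu$ is
thick, then $S^+(\nu_n,g_n)\to S^+(\mu,g)$.
\end{theorem}

\begin{proof}
Pass to a subsequence with $S^+(\nu_n,g_n)\to S$. We must prove
$S\ge S^+(\mu,g)$. We may assume that the interior of one coordinate cube
$\sigma:I^D\to X$ has positive measure for every $\nu_n$.

Choose $a_n\to0$ small enough, and then $T_n$ large. The Brin--Katok formula
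\cite{BK}, Birkhoff's theorem and (P1) provide a $(T_n,3a_n)$-separated set of
at least $e^{T_n(h_\mu(g)-o(1))}$ points $y$ with the following properties.
Their empirical measures tend to $\mu$ uniformly, and the balls
$B_{T_n}(y,a_n)$ for $g_n$ lie in the cube and have volume at least
$e^{-T_n(S+o(1))}$. Let $\sigma_*\zeta_n$ be the average of the normalized
volumes on these balls. A set as in (Z2) meets at most one ball, so we have an
approximating sequence. Proposition~\ref{prop:limit}(iii) applies with
$b=S-h_\mu(g)$ and gives
\begin{equation}\label{eq:jac}
 \EE\bigl[-\log|\det d\theta_0(u_0)|\bigr]\le S+C/r .
\end{equation}

Put $A_N=dg^N(x_0)\,d\psi_0(u_0)$ and $L_N=d(\theta_1\cdots\theta_N)(u_N)$. Then
$\|L_N\|\le1$ and $\|A_NL_N\|=\|d\psi_N(u_N)\|\le K$. Consequently
\[
 |\det L_N|\,\|\wedge^kA_N\|\le K^k,\qquad k=k(x_0).
\]
On the event $\Omega_r$, defined with $\pi=\mathrm{id}$, the map $d\psi_0(u_0)$
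is onto $E^u(x_0)$. There $\frac1N\log\|\wedge^kA_N\|\to S^+(x_0)$. By
stationarity and Fatou's lemma, the left side of \eqref{eq:jac} is at least
$\EE[1_{\Omega_r}S^+(x_0)]$. Let $r\to\infty$.
\end{proof}

\section{Generic thickness on the flag bundle}\label{sec:generic}

Let $\pi:\wh M\to M$ be the bundle of complete flags
$F_1\subset\dots\subset F_d$ in $TM$. Put $D=\dim\wh M$, and let $\wh f$ be the
map induced by $df$. Choose a metric for which $\pi$ is $1$-Lipschitz, and embed
$\wh M$ isometrically in a Euclidean space $\mathbb R^e$.

If thickness fails, a hypersurface of an unstable manifold passes many times
through a single thin Bowen ball. The two objects have dimensions adding up to
$D-1$, so each passage is an unlikely coincidence. The number of ways to choose
the two objects does not depend on the number of passages.

\subsection{Clusters}

A \emph{type} is a triple $(\ell,k,\beta)$ of integers $\ell\ge1$ and
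$1\le k<D$ and a rational $\beta\in(0,1)$. Given a type and a length $n$, put
\[
 \kappa=\frac1{8D\ell^2},\qquad s=\frac3\kappa,\qquad
 t=\lfloor\kappa n\rfloor,\qquad\eta=e^{-n/\ell},\qquad\varrho=e^{-\sqrt n}.
\]
An integer $m=m(\ell)$ and a number $\eps=\eps(\ell)\in(0,\kappa/3)$ will be
fixed in the proof of Lemma~\ref{lem:random}.

\begin{definition}
The map $f$ has an \emph{$n$-cluster} of type $(\ell,k,\beta)$ if $f^{\pm1}$ and
$\wh f^{\pm1}$ are $e^\ell$-Lipschitz and there are $z_1,\dots,z_m\in\wh M$, with
projections $x_i=\pi z_i$, such that:
\begin{enumerate}[label=(C\arabic*),leftmargin=11mm]
\item all the points $\wh f^{-t}z_i$ lie within $\eta^2$ of the image of one
polynomial map $P:[-1,1]^{k-1}\to\mathbb R^e$ of degree at most $s$, with
coefficients in $[-n,n]$;
\item $e^{-2\ell\eps n}\le d(x_i,x_j)\le\varrho$ for $i\ne j$, and
$d(f^px_i,x_i)\ge20\varrho$ for $0<|p|\le n$;
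\item $d(\wh f^pz_i,\wh f^pz_1)\le e^{-\beta n}$ for $1\le p\le n-t$, and
$B_{n-t}(\wh fz_1,4e^{-\beta n})$ contains at most $\eta^{k-D}$ points at mutual
distances $>\eta$.
\end{enumerate}
\end{definition}

By compactness, and because Bowen balls are open, having an $n$-cluster of a
given type is a closed condition on $f$.

\begin{lemma}[Removal of clusters]\label{lem:random}
Given $f\in\Diff^\infty(M)$ and finitely many types, there are maps
$f^{(n)}\to f$ in $C^\infty$ such that, for large $n$, the map $f^{(n)}$ has no
$n$-cluster of these types.
\end{lemma}

\begin{proof}
\step{Step 1: a random perturbation.}
Let $c$ range over a maximal $\varrho$-separated subset of $M$. Let $b_c$ be a
bump function equal to $1$ on $B(c,3\varrho)$ and supported in $B(c,4\varrho)$,
with $C^r$ norm $O(\varrho^{-r})$. Let $V_c$ be a polynomial vector field in
normal coordinates at $c$, of a fixed degree that is at least $2m$ for all the
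given types. Take all coefficients independent and uniform in $[-1,1]$. Put
\[
 V=e^{-n^{3/4}}\sum_cb_cV_c,\qquad F(x)=f(\exp_xV(x)).
\]
Then $F\to f$ in $C^\infty$, uniformly in the coefficients. We show that, for
each type, the probability that $F$ has an $n$-cluster tends to zero.

Fix $c$, condition on all the other fields $V_{c'}$, and let $G$ be the map
obtained by setting $V_c=0$. Let $z_i',z_i''\in\wh M$, for $1\le i\le m$, be fixed
points such that the $\pi z_i'$ lie in $B(c,3\varrho)$ and are
$\frac12e^{-2\ell\eps n}$-separated. We claim that
\begin{equation}\label{eq:prob}
 \PP\bigl(d(\wh Fz_i',z_i'')\le2e^\ell\eta\text{ for all }i\bigr)
 \le\eta^{mD}e^{C_m\ell\eps n+o(n)},
\end{equation}
where $C_m$ depends only on $m$ and $d$.

Indeed, at $\delta$-separated points $v_1,\dots,v_m$ of the unit ball, any
$1$-jets can be interpolated by sums of affine multiples of
$\prod_{j\ne i}|v-v_j|^2$. The interpolation operator has norm
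$O(\delta^{-4m})$. So the $1$-jets of $V$ at the points $\pi z_i'$ have joint
density at most $e^{C_m\ell\eps n+o(n)}$. The point $\wh Fz_i'$ is a smooth
function of the $1$-jet of $V$ at $\pi z_i'$. This function is uniformly a
submersion near the zero jet, because $\mathrm{GL}_d$ acts transitively on
flags. The $i$th condition thus defines a set of jets of volume $O(\eta^D)$,
and \eqref{eq:prob} follows.

\step{Step 2: describing a cluster in terms of $G$.}
Suppose that $F$ has a cluster with $d(x_1,c)\le\varrho$. For large $n$, the map
$\wh G$ is $e^{2\ell}$-Lipschitz. By (C2), the points $F^px_i$ with $0<|p|\le n$
are at distance at least $18\varrho$ from $c$. Hence
$z_i=\wh G^t(\wh F^{-t}z_i)$, and the orbits and the Bowen ball in (C3) are the
same for $\wh G$ as for $\wh F$.

Round the coefficients of $P$ to multiples of $\eta^3$, obtaining $P'$. The
points of $\wh M$ within $2\eta^2$ of the image of $P'$ are covered by
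$O((ne^{2\ell t}/\eta)^{k-1})$ sets of diameter $\eta e^{-2\ell t}$. Since
$e^{2\ell t}\le\eta^{-1/(4D)}$, their image under $\wh G^t$ has an $\eta$-dense
subset $E'$ with $\#E'\le\eta^{1/2-k}$. We fix $E'$ in terms of $G$ and $P'$
alone. Each $z_i$ is within $\eta$ of some $z_i'\in E'$.

Next take, in a fixed $e^{-4\ell n}$-net of $\wh M$, a point $w$ nearest to
$\wh Fz_1$. The ball $B_{n-t}(w,2e^{-\beta n})$ for $\wh G$ contains all the
points $\wh Fz_i$ and is contained in the ball in (C3). So it has an
$\eta$-dense subset $E''$ with $\#E''\le\eta^{k-D}$, which we fix in terms of $G$
and $w$ alone. Each $\wh Fz_i$ is within $\eta$ of some $z_i''\in E''$. The
points $z_i',z_i''$ satisfy the hypotheses of Step~1, and the event in
\eqref{eq:prob} occurs.

\step{Step 3: the union bound.}
There are at most $e^{C_\ell n}$ choices of $(c,P',w)$, where $C_\ell$ does not
depend on $m$ or $\eps$. For each of them there are at most
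$\eta^{m(1/2-D)}$ choices of the points $z_i',z_i''$. By \eqref{eq:prob}, the
probability of a cluster is at most
\[
 \exp\Bigl(n\bigl(C_\ell-\tfrac m{2\ell}+C_m\ell\eps+o(1)\bigr)\Bigr).
\]
Fix $m>2\ell(C_\ell+2)$, and then $\eps<\min\{\kappa/3,1/(C_m\ell)\}$.
\end{proof}

Enumerate the types. Let $\mathcal R$ be the set of maps $f$ such that, for
every $J$, there is $n\ge J$ for which $f$ has no $n$-cluster of the first $J$
types. By Lemma~\ref{lem:random} and Baire's theorem, $\mathcal R$ is a dense
$G_\delta$ set.

\subsection{Absence of clusters implies thickness}

\begin{proposition}[Generic thickness]\label{prop:generic}
If $f\in\mathcal R$, then every $\wh f$-invariant probability $\wh\mu$ with
$h(x)>0$ almost everywhere is thick.
\end{proposition}

\begin{proof}
There is an infinite set $\cN$ such that, for each type, $f$ has no $n$-cluster
when $n\in\cN$ is large. Each of (P2), (P4), (P5), with rational parameters,
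holds for large lengths almost everywhere on the invariant set where the
parameters are admissible. We use the invariance of $\wh\mu$ and the
Borel--Cantelli lemma to replace $\cN$ by a sparse subset with the following
property. For all $y$ in a set $Y$ of typical points of full measure, all
$\ell$, all admissible rational parameters and all large $n\in\cN$:
\begin{itemize}
\item (P2) and (P4) hold at $\wh f^{t+1}y$ with length $n-t$;
\item (P5) holds for $f$ at $\pi\wh f^ty$ with length $n$.
\end{itemize}
Here (P5) is available for $f$ by Lemma~\ref{lem:fiber}.

Fix $x\in Y$, and write $\rho=\rho_x$, $h=h(x)$ and $k=k(x)$. Choose $\ell$ such
that $\chi^u(x)>2/\ell$ and $f^{\pm1},\wh f^{\pm1}$ are $e^\ell$-Lipschitz. Put
\[
 c=\eps h/10,\qquad\alpha=c\ell/3,\qquad t_0=t-\lfloor\eps n\rfloor,
\]
so that $t_0\ge\kappa n/2$ for large $n$. By (P4) there is a rational $\beta$
such that, for $y\in Y\cap W^u(x)$ and large $n\in\cN$,
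\begin{equation}\label{eq:mass}
\begin{aligned}
 \rho\bigl(B_{t_0}(y,\tfrac14e^{-\beta n})\bigr)&\ge e^{-t_0h-cn},\\
 \rho\bigl(B_{n-t}(\wh f^{t+1}y,\tfrac14e^{-\beta n})\bigr)&\ge e^{-(n-t)h-cn}.
\end{aligned}
\end{equation}
Let $r$ be given by Lemma~\ref{lem:sard} for $j,s,\alpha$, and let $Z$ be one of
the sets it provides for a $C^r$ map $I^j\to W^u(x)$. Intersect $Z$ with $Y$ and
subdivide it countably, so that all the preceding estimates, and (P3), hold
uniformly on $Z$. We show that $\bar h_\cN(Z)\le h-c$.

Suppose not. By Lemma~\ref{lem:fiber}, there are $a>0$ and infinitely many
$n\in\cN$ for which $Z$ contains at least $e^{n(h-c)}$ points with
$(n,a)$-separated projections. Give each such point $y$ three labels:
\begin{itemize}
\item a hypersurface from Lemma~\ref{lem:sard} passing within $\eta^3$ of $y$;
\item a ball $B_{t_0}(\cdot,\frac12e^{-\beta n})$ containing $y$;
\item a ball $B_{n-t}(\cdot,\frac12e^{-\beta n})$ containing $\wh f^{t+1}y$.
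\end{itemize}
There are $\eta^{-3\alpha}=e^{cn}$ hypersurfaces. Take the centers of the balls
in maximal separated sets. By \eqref{eq:mass}, the number of triples of labels
is then at most
\[
 e^{(t_0+n-t)h+3cn}=O(e^{n(h-7c)}).
\]
For large $n$, some $m$ points $y_1,\dots,y_m$ have the same labels. Put
$z_i=\wh f^ty_i$.

The third label and (P2), with $\chi=2/\ell$, give (C3). The third label also
gives $d(x_i,x_j)\le e^{\ell-\beta n}\le\varrho$. The orbits of $\pi y_i$ and
$\pi y_j$ can become $a$-separated only at a time in $[t_0,t]$, so
$d(x_i,x_j)\ge ae^{-\ell\eps n}$. Together with (P5), this gives (C2).

By the second label and (P3), the points $y_i$ lie within leaf distance
$e^{-2t_0/\ell}\le\eta^\kappa$ of $y_1$. In that region their common
hypersurface differs from a Taylor polynomial of degree less than $s$ by
$O(\eta^{\kappa s})=O(\eta^3)$. This gives (C1). We have found an $n$-cluster for
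arbitrarily large $n\in\cN$, a contradiction.
\end{proof}

\subsection{Proof of Theorem A}

By Lemma~\ref{lem:ergodic}, assume that the $\nu_n$ are ergodic. Let
$\Phi_{q,f}=\log\|\wedge^q(df|_{F_q})\|$, a continuous function on $\wh M$, with
$\Phi_{0,f}=0$. For an ergodic measure $\wh\rho$ projecting to $\rho$, the numbers
$a_i=\int(\Phi_{i,f}-\Phi_{i-1,f})\,d\wh\rho$ are the exponents of $\rho$ in some
order. The vertical tangent bundle of $\wh M$ has an invariant filtration with
quotients $\operatorname{Hom}(F_i/F_{i-1},F_j/F_{j-1})$ for $i<j$. Therefore
\begin{equation}\label{eq:flag}
 S^+(\wh\rho,\wh f)=S^+(\rho,f)+\sum_{i<j}(a_j-a_i)^+ .
\end{equation}

Each $\nu_n$ has an ergodic lift $\wh\nu_n$ with $a_1\ge\dots\ge a_d$. To obtain
it, refine the fast Oseledets filtration measurably to a complete flag, average
the iterates of the resulting lift, and take an ergodic component of a limit.
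Pass to a subsequence with $\wh\nu_n\to\wh\mu$. By Lemma~\ref{lem:fiber},
$(\wh f_n,\wh\nu_n)\to(\wh f,\wh\mu)$ entropically, and the components of
$\wh\mu$ have positive entropy. Proposition~\ref{prop:generic},
Theorem~\ref{thm:thick} and \eqref{eq:flag} give
\[
 S^+(\mu,f)\le S^+(\wh\mu,\wh f)=\lim S^+(\wh\nu_n,\wh f_n)
 =\lim S^+(\nu_n,f_n)\le S^+(\mu,f).
\]
Equality holds throughout. By \eqref{eq:flag}, almost every component of
$\wh\mu$ has $a_1\ge\dots\ge a_d$. Hence, for every $q$,
\[
 S_q(\nu_n,f_n)=\int\Phi_{q,f_n}\,d\wh\nu_n
 \longrightarrow\int\Phi_{q,f}\,d\wh\mu=S_q(\mu,f).
\]
This applies within every subsequence, which proves the theorem.\qed

\section{An entropic invariance principle}\label{sec:invariance}

We now apply Section~\ref{sec:charts} to disks whose dimension is exactly the
unstable dimension. Their limits are smooth sections over unstable manifolds.

\subsection{Limit sections}

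Let $g_n\to g$ be projective extensions of $f_n\to f$ on a bundle
$\pi:X\to M$. Consider an approximating sequence for $(g,\wh\mu)$ in which each
$\pi\sigma_n$ is an embedded $k$-disk $W_n$. The disk $g_n^t\sigma_n$ is then the
graph of a section over $f_n^tW_n$. Call the time $t$ \emph{$R$-regular} for
$y\in W_n$ if, on the intrinsic $R$-ball around $f_n^ty$, this section is
$R^{-1}$-Lipschitz and the intrinsic distance to $f_n^ty$ is at most twice the
distance in $M$.

\begin{proposition}[Invariance principle]\label{prop:invariance}
Assume that $\mu=\pi_*\wh\mu$ is thick and has $k$ positive exponents almost
everywhere. Then the following hold, the first along a subsequence.
\begin{enumerate}[label=\textnormal{(\roman*)},leftmargin=10mm]
\item For each $\delta>0$ there is $R>0$ such that, for large $n$, a random time
$t<T_n$ is $R$-regular for a $\zeta_n$-random point with probability
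$>1-\delta$.
\item Let $B\subset X$ be an invariant Borel set with $\wh\mu(B)>0$. There is a
set $Y\subset M$ of positive measure, invariant modulo zero, such that each
$x\in Y$ has a neighborhood $U$ in $W^u(x)$ and a $C^\infty$ section $V:U\to X$
with $V(U\cap Y)\subset B$.
\end{enumerate}
\end{proposition}

\begin{proof}
\step{Step 1: the limit section.}
By Skorokhod's theorem, we may assume that the processes of
Section~\ref{sec:charts} converge almost surely. Put $x=\pi x_0$. Since $j=k$,
the event $\Omega_r$ says that $u_0$ is an interior point and $d(\pi\psi_0)(u_0)$
has rank $k$. By \eqref{eq:recursion}, the same then holds at all earlier times.
Stationarity shows that $\Omega_r$ is shift-invariant modulo zero.

On $\Omega_r$, each $\pi\psi_{-m}$ embeds a ball around $u_{-m}$. Its image
contains a leaf ball around $f^{-m}x$ whose radius is positive and stationary in
$m$. Let $K\subset W^u(x)$ be a compact disk around $x$. By recurrence,
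$f^{-m}K$ lies in that leaf ball for some $m$. Then
\begin{equation}\label{eq:section}
 V=g^m\circ\psi_{-m}\circ(\pi\psi_{-m})^{-1}\circ f^{-m}
\end{equation}
is a $C^{r-1}$ section over $K$ with $V(x)=x_0$. Its graph is the $C^1$ limit of
neighborhoods of the marked points in the embedded disks $g_n^t\sigma_n$.

Two such neighborhoods, obtained from different $m$ or $r$, are graphs over $K$
for a fixed tubular projection. They lie in the same embedded $k$-disk and share
a point, so they coincide by connectedness. Hence $V$ does not depend on $m$ or
$r$. Since $\PP(\Omega_r)\to1$, it is almost surely a $C^\infty$ section over all
of $W^u(x)$. The $C^1$ convergence proves (i).

\step{Step 2: the section is independent of the position in the leaf.}
Let $\xi$ be a measurable partition subordinate to the unstable manifolds of
$\mu$, as in \cite{LY}. Its atoms are relatively compact in the leaves, the
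partitions $f^{-N}\xi$ increase to the partition into points, and
$\Ent(f^{-N}\xi\mid\xi)=Nh$, where $h=h_\mu(f)$. Put
\[
 \cV=(\xi(x),V|_{\xi(x)}),\qquad b_N=\Ent(f^{-N}\xi\mid\cV)\le Nh .
\]
The value of $\cV$ at time $N$ is determined by $\cV$ and $f^{-N}\xi$. So
$(b_N)$ is subadditive.

For every finite partition $\mathcal P$ of $M$, Lemma~\ref{lem:fiber} gives
\[
 \Ent(\cQ^N\mid f^{-N}\xi)\le\Ent(\cQ^N\mid\mathcal P^N)
 +\sum_{i<N}\Ent(\mathcal P\mid f^{-i}\xi)
 \le N(h-h_\mu(f,\mathcal P))+o(N).
\]
Thus $b_N\ge\Ent(\cQ^N\mid\cV)-o(N)$.

On $\Omega_r$, the variable $\cV$ is a function of $\Psi$ and of a countably
valued variable $J$. This variable records an integer $m$ and a rational ball
for which \eqref{eq:section} applies on $\xi(x)$, together with a rational point
sent into $\xi(x)$ by $\pi\psi_0$. Put $J=0$ off $\Omega_r$. Conditioning on $J$
changes the entropy of $\cQ^N$ by $o(N)$, as one sees by truncating $J$.
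Conditioned on $\Omega_r^c$, the law of $x_0$ is invariant, with entropy at most
$\htop(f)$. Therefore
\[
 \Ent(\cQ^N\mid\cV)\ge\Ent(\cQ^N\mid\cV,\Psi,J)
 \ge\Ent(\cQ^N\mid\Psi)-N\,\PP(\Omega_r^c)\,\htop(f)-o(N).
\]
Use Proposition~\ref{prop:limit}(ii) and let $r\to\infty$. We get
$\lim b_N/N\ge h$, so $b_N=Nh$ for all $N$ by subadditivity. This equality says
that $\cV$ and $x$ are conditionally independent given $\xi(x)$.

\step{Step 3: selection.}
The graph of $V$ lies in $W^u(x_0)$. Almost everywhere, $1_B$ is a function of
the backward Birkhoff averages. Hence the event $\{x_0\in B\}$ is determined by
$\cV$ modulo zero. By Step~2,
\[
 \PP(x_0\in B\mid x)=\PP(x_0\in B\mid\xi(x)).
\]
The left side is the density of $\pi_*(\wh\mu|_B)$ with respect to $\mu$, an
invariant function. On almost every atom where it is positive, Step~2 shows that
a set of values of $\cV$ of positive probability send almost every point of the
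atom into $B$. Select one such value measurably. Let $Y$ consist of the points
that are interior to one of these atoms and are sent into $B$ by the selected
section.
\end{proof}

\subsection{Proof of Theorem B}

Assume that the $\nu_n$ are ergodic. By \cite[\S2.4]{E}, there is $k$ such that
almost all components of $\mu$, and the $\nu_n$ for large $n$, are hyperbolic
with $k$ positive exponents, and $\lambda_{k-1}(f)\le\lsec(f)$. Since
$S^+(x)-\chi^u(x)\le\lambda_{k-1}(f)$, Lemma~\ref{lem:gapthick} shows that $\mu$
is thick.

Suppose that $\lim S_q(\nu_n,f_n)<S_q(\mu,f)$ along a subsequence. We use the
local entropy formula for unstable conditional measures \cite{LY}, in the form
given in \cite[\S4.1]{E}. It provides an unstable disk $W_n$, a radius $a_n$, and
a normalized restriction $\zeta_n$ of a conditional measure of $\nu_n$, such that
intrinsic Bowen balls of radius $a_n$ and large length $T$, centered on the
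support, have measure at most $e^{-T(h_{\nu_n}(f_n)-1/n)}$. Restricting further,
we make the empirical measures and the finite-time exponents converge uniformly.
Lift $W_n$ to $\wh M$ by any smooth flag field with $F_k=TW_n$.

For large $T_n$, a subsequence is an approximating sequence for some
$(\wh f,\wh\mu)$ with $\pi_*\wh\mu=\mu$. Using Theorem~\ref{thm:thick}, we have
\[
 \int\Phi_{k,f}\,d\wh\mu=\lim S^+(\nu_n,f_n)=S^+(\mu,f),\qquad
 \int\Phi_{q,f}\,d\wh\mu\le\lim S_q(\nu_n,f_n)<S_q(\mu,f).
\]
The first relation forces $F_k=E^u$ almost everywhere. Let $B$ be the invariant
set of flags over typical points $x$ for which $F_k=E^u(x)$ and $F_q$ has volume
growth less than $S_q(\rho_x,f)$. The second relation gives $\wh\mu(B)>0$. By
Proposition~\ref{prop:invariance}(ii), a positive proportion of the components of
$\mu$ have a smooth slow $q$-plane field. This contradicts the hypothesis.\qed

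\section{The spectrum at maximal entropy}\label{sec:mme}

Smooth slow fields may exist for a measure of maximal entropy. We take one of
the largest possible rank and measure growth in the quotient.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Assume that the $\nu_n$ are ergodic and that $S_q(\nu_n,f)$ converges. It
suffices to show that the limit is at least $\lambda:=S_q(\mu,f)$. The measure
$\mu$ has maximal entropy. As in the proof of Theorem~\ref{thm:B}, it is thick
and hyperbolic with $k$ positive exponents.

\step{Step 1: the coding.}
The map $f$ is SPR by \cite[Theorem~B]{E}. So finitely many Borel homoclinic
classes carry all ergodic measures of large entropy, and each of them is SPR
\cite{SPR}. We may assume that one class carries all the $\nu_n$. By
\cite[\S8 and Theorem~10.5]{SPR}, there are an irreducible SPR Markov shift
$\Sigma$ of entropy $\htop(f)$ and an equivariant H\"older map
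$\varpi:\Sigma\to M$ such that, for large $n$, the measure $\nu_n$ has an ergodic
lift $\bar\nu_n$ with the same entropy. Fix $C_0$ and $\vartheta<1$ such that
sequences agreeing on $[-N,N]$ have images within $C_0\vartheta^N$.

By \cite{RS}, the $\bar\nu_n$ converge on cylinders to the measure of maximal
entropy $\bar\mu$ of $\Sigma$. This is an ergodic Markov measure of full support.
In particular, $\mu=\varpi_*\bar\mu$ is ergodic.

Put $A=\wedge^qdf$. Call a vector $v$ \emph{slow} if
$\limsup\frac1N\log|A^Nv|<\lambda$, and call a subspace slow if all its vectors
are. Choose $\gamma>0$ such that all exponents of $A$ other than $\lambda$ are
less than $\lambda-\gamma$. Ruelle's perturbation theorem
\cite[Theorem~4.1]{Ruelle} states that small, exponentially decaying
perturbations of a forward regular sequence of matrices have the same exponents,
with uniform constants in the growth estimates. Apply it after discarding
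finitely many terms. For $\bar\mu$-almost every $\omega$ we obtain a constant
$K(\omega)$, depending only on $(\omega_i)_{i\ge0}$, such that
\begin{equation}\label{eq:ruelle}
 |A^Nv|\le K(\omega)e^{N(\lambda-\gamma)}|v|\qquad(N\ge0)
\end{equation}
whenever $v$ is a slow vector at $\varpi(\omega')$ and $\omega_i'=\omega_i$ for
all $i\ge0$.

\step{Step 2: a slow field of maximal rank.}
Let $e\ge0$ be the largest integer for which there is a set $Y$ of full measure
with the following property: each $x\in Y$ has a neighborhood $U\subset W^u(x)$
with a smooth field $G$ of $e$-planes in $\wedge^qTM$ that is slow on $U\cap Y$.
Then $e<\binom dq$.

Take a $\bar\mu$-typical sequence $z$, and such a pair $(U,G)$ at $\varpi(z)$.
The sequences that agree with $z$ up to a large positive index are mapped into
$U$, because their backward orbits stay exponentially close to that of
$\varpi(z)$. After shifting $z$ and iterating $U$, we get a smooth $k$-disk $W$
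containing $\varpi(\Sigma_z)$, where
$\Sigma_z=\{\omega:\omega_i=z_i\text{ for }i\le0\}$. It carries a smooth field
$G$ such that
\begin{equation}\label{eq:slowae}
 G(\varpi\omega)\text{ is slow for almost every }\omega\in\Sigma_z,
\end{equation}
with respect to the Markov chain of $\bar\mu$ started at $z_0$. Extend $G$ to a
smooth flag field $G\subset G'$ on $W$ with $\dim G'=e+1$. This is a disk
$\sigma$ in the corresponding flag bundle $X$ of $\wedge^qTM$.

For large $n$, the cylinder $\{\omega_0=z_0\}$ has positive $\bar\nu_n$-measure.
Choose $a_n$ small. Then choose in this cylinder a set of positive measure and
small diameter on which Birkhoff averages converge uniformly and
$\nu_n(B_T(\varpi\omega,2a_n))\le e^{-T(h_{\nu_n}(f)-1/n)}$ uniformly for large
$T$. Restrict $\bar\nu_n$ to this set, normalize, and replace the past of each
sequence by that of $z$. This gives a random $\omega\in\Sigma_z$; let $\zeta_n$
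be the law of $y=\varpi\omega\in W$.

Replacing the past moves the $t$th iterate by at most $C_0\vartheta^t$. So, for
large $T_n$ and along a subsequence, we have an approximating sequence for a lift
$\wh\mu$ of $\mu$ to $X$. Subadditivity gives
$\log\|A^{T_n}(y)\|\le T_n(S_q(\nu_n,f)+o(1))$, whence
\begin{equation}\label{eq:quotient}
 \int\log\|A|_{G'/G}\|\,d\wh\mu\le\lim S_q(\nu_n,f).
\end{equation}

\step{Step 3: the plane $G$ is slow $\wh\mu$-almost everywhere.}
Fix $\delta>0$ and $K$ with $\bar\mu\{K(\cdot)>K\}<\delta$. Let
$\mathcal K\subset X$ be the compact set of flags with
$\|A^N|_G\|\le Ke^{N(\lambda-\gamma)}$ for all $N\ge0$.

Let $t$ be uniform in $[0,T_n)$, and let $L$ be a large integer. Define $\omega'$
by keeping $\omega$ up to the index $t+L$ and continuing with the Markov chain of
$\bar\mu$. Put $y'=\varpi\omega'$. Every admissible word has positive probability
for this chain, so $G(y')$ is almost surely slow by \eqref{eq:slowae}. As
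$n\to\infty$, the law of $(\omega'_{t+i})_{i\ge0}$ converges in total variation
to that of the future under $\bar\mu$. By \eqref{eq:ruelle}, for large $n$ the
$t$th iterate of the flag at $y'$ lies in $\mathcal K$ with probability
$>1-\delta$.

We compare this flag with the $t$th iterate of the flag at $y$. Let
$\Lambda=\|df\|_\infty$, and choose $b\in(0,1)$ with $\Lambda^b\vartheta\le1$. By
Proposition~\ref{prop:invariance}(i) and the maximal inequality, there is $R$,
independent of $L$, such that the following holds with probability $>1-\delta$
for large $n$. In every interval $[i,t]$ with $i\ge0$, the proportion of times
that are not $R$-regular for $y$ is at most $b$. In particular, $t$ is regular.

Let $d_i$ be the intrinsic distance between $f^iy$ and $f^iy'$ in $f^iW$. Their
distance in $M$ is at most $C_0\vartheta^{L+t-i}$ for $i\le t$. We claim that
\[
 d_i\le C_1\vartheta^{L+t-i}\quad\text{for $i=0$ and for every regular $i\le t$},
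\]
where $C_1\ge2C_0$ depends only on $C_0$ and $W$. For $i=0$ this holds because
$W$ is a fixed embedded disk. If $i<i'$ are consecutive among these times, then
$i'-i\le1+b(t-i)$. For large $L$ it follows that
\[
 d_{i'}\le\Lambda^{i'-i}d_i\le\Lambda C_1\vartheta^L<R,
\]
and regularity of $i'$ proves the claim at $i'$.

The two flags at time $t$ are thus within $C_1\vartheta^L/R$ of each other.
Letting $n\to\infty$ and then $L\to\infty$ gives
$\wh\mu(\mathcal K)\ge1-2\delta$. This proves Step~3.

\step{Step 4: conclusion.}
Suppose that $G'$ were slow on a set of positive $\wh\mu$-measure. Since $\mu$ is
ergodic, Proposition~\ref{prop:invariance}(ii) would contradict the maximality
of $e$. So, almost everywhere, $\lambda$ is an exponent of $A|_{G'}$ and not of
$A|_G$. It is therefore the exponent of the quotient, and the left side of
\eqref{eq:quotient} equals $\lambda$.
\end{proof}

\section{Examples}\label{sec:examples}

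In both examples a rare quarter-turn exchanges two unstable directions. Below,
$C$ denotes a large constant that is independent of the integers $p$ and $m$.

\subsection{A jump below maximal entropy}

\begin{proof}[Proof of Proposition~\ref{prop:ex1}]
Let $L$ be the product of two copies of
$\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, acting on
$\mathbb T^4$. Then $L^p$ multiplies the plane $E^u$ by a scalar $e^H$ and the
plane $E^s$ by $e^{-H}$. Take disjoint small boxes $B_0,B_1$, each a product of
squares in $E^u$ and $E^s$. Take a diffeomorphism $\phi$ that is affine near each
box. Its linear part is the identity on $E^s$. On $E^u$ it is
$\operatorname{diag}(2,\frac12)$ near $B_0$ and the quarter-turn near $B_1$. Put
$f=L^p\circ\phi$. For every invariant measure,
\begin{equation}\label{eq:base}
 S_1,S_3\le H+C,\qquad S_2\le2H+C,\qquad S_4\le C .
\end{equation}
Recall that $\lambda_q$ is the supremum of $S_q$ over invariant measures. Hence
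$\lsec(f)\le H+C$.

Let $B_i'$ be the middle half of $B_i$. Since $L$ is mixing, $f(B_i')\cap B_j'$
has volume bounded below for large $p$. Each of its components has volume
$O(e^{-2H})$. So $f(B_i)$ crosses $B_j$ strictly, in the Markov sense, at least
$J=\lceil e^{2H-C}\rceil$ times. Keep exactly $J$ crossings for each pair
$(i,j)$, and let $R\subset B_0\cup B_1$ be the union of their preimages. The
maximal invariant set $\Lambda$ of $R$ lies in the interior of $R$. It is a
horseshoe, conjugate to the full shift on $\{0,1\}\times\{1,\dots,J\}$. Let
$\Lambda_0$ be the part that stays in $B_0$.

Let $\mu$ be the uniform Bernoulli measure on $\Lambda_0$. Let $\nu_n$ be the
product of the periodic measure of $0^n1$ with the uniform Bernoulli measure on
$\{1,\dots,J\}^{\mathbb Z}$. These measures are ergodic, $\nu_n\to\mu$, and all
have entropy $\log J$, which exceeds $\lsec(f)$ for large $p$. We have
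$\chi_1(\mu,f)=H+\log2$. Over two periods of $0^n1$, the derivative on $E^u$ is
the scalar $-e^{2(n+1)H}$. So $\chi_1(\nu_n,f)=H$.
\end{proof}

\subsection{A jump along measures of maximal entropy}

\begin{proof}[Proof of Proposition~\ref{prop:ex2}]
We keep $f$, $R$, $\Lambda$ and $\Lambda_0$, and add a fiber that produces
entropy only over chosen base orbits.

\step{The limit map.}
Write $S^2=\mathbb R^2\cup\{\infty\}$, and let $\mathbb D$ be the open unit disk.
Let $K$ be Katok's smooth area-preserving Bernoulli map of $\mathbb D$
\cite{Katok}, extended by the identity. Let $\psi^a$ be the flow of
$-\alpha\,\partial_{w_2}$, where $\alpha\ge0$ has compact support and equals $1$
on the ball of radius $10$. Take a smooth function $a:\mathbb T^4\to[0,2]$ that
vanishes near $\Lambda\cap B_0$ and equals $2$ outside $R\cap B_0$. Put
\[
 F(x,w)=\bigl(f(x),\psi^{a(x)}K^m(w)\bigr).
\]
The exponents of $F$ are those of the base together with two fiber exponents.
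The latter are at most $Cm$, and their sum is at most $C$. By \eqref{eq:base},
\[
 \lambda_q(F)\le\max\{2H+2C,\;H+C+Cm\}\qquad(q\ne3).
\]
On the other hand, $\htop(F)\ge2H-C+m\,\htop(K)$. Choose $m$ with
$m\,\htop(K)>3C$, and then $p$ so large that $H>Cm$. Then
$\htop(F)>2H+2C\ge\lsec(F)$.

\step{The perturbation.}
The map $K^m$ is transitive on $\overline{\mathbb D}$. By \cite[\S6]{BCSMME}, all
its ergodic measures of positive entropy are homoclinically related to one
periodic saddle orbit $P$. Area is one of these measures, so $W^u(P)$ and
$W^s(P)$ are dense in $\mathbb D$.

The disks $\psi^2\mathbb D$ and $\mathbb D$ touch at $(0,-1)$. Hence there are
isotopies $(\kappa_n^\tau)_{0\le\tau\le1}$, supported in the ball of radius
$\frac12$ around this point and tending to the identity in $C^\infty$, such that
$\kappa_n^1\psi^2W^u(P)$ meets $W^s(P)$ transversally at some point. Take a
smooth function $c:\mathbb T^4\to[0,1]$, supported in $R\cap B_1$ and equal to
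$1$ near $\Lambda\cap B_1$. Put
\[
 F_n(x,w)=\bigl(f(x),\kappa_n^{c(x)}\psi^{a(x)}K^m(w)\bigr).
\]
Let $O=\{x_*\}\times P$, where $x_*\in\Lambda_0$ is a fixed point. For $F_n$, the
orbit $O$ has a transverse homoclinic orbit that passes over $B_1$ exactly once.

\step{Location of the maximal measures.}
A point that leaves $\mathbb D$ enters $\{w_2\le0\}\setminus\mathbb D$, and all
fiber maps send this set into itself. Outside $\mathbb D$, each fiber map either
fixes $w$ or decreases $w_2$. So, for an ergodic measure that is not carried by
$\mathbb T^4\times\mathbb D$, the coordinate $w$ is constant and the entropy is
at most $2H+C$. Since $\psi^2\mathbb D\cap\mathbb D=\varnothing$, an orbit that
stays in $\mathbb T^4\times\mathbb D$ lies over $\Lambda_0$ for $F$, and over
$\Lambda$ for $F_n$. All measures of maximal entropy are carried by such orbits.

Choose ergodic measures of maximal entropy $\mu_n$ for $F_n$, with
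$\mu_n\to\mu$ along a subsequence. By \cite[Theorem~B]{E}, the convergence is
entropic, and $\mu$ is a finite combination of ergodic maximal measures of $F$.
These live on $\Lambda_0\times\mathbb D$, where $F=f\times K^m$, and their
projections to $\mathbb D$ have positive entropy. So they have
$\chi_1=H+\log2$ and are homoclinically related to $O$. The homoclinic capture
lemma of \cite[\S6.2]{E} states that ergodic maximal measures converging to $\mu$
are eventually related to the continuation of any periodic orbit in the class of
a component of $\mu$. Thus $\mu_n$ is homoclinically related to $O$ for large
$n$.

\step{The exponents of $\mu_n$.}
Over $\Lambda$, the derivative permutes the two coordinate axes of $E^u$, and it
exchanges them exactly over $B_1$. We show that this two-point extension of
$\mu_n$ is ergodic. Both axes then have the same growth rate. The two rates add
up to $2H$, so $\chi_1(\mu_n,F_n)=H$, as required.

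Realize the extension smoothly by adding a circle coordinate
$z\in\mathbb R/\mathbb Z$ with
\[
 z\longmapsto z-\tfrac1{20}\sin4\pi z+\beta(x),
\]
where $\beta$ is smooth, $\beta=0$ near $B_0$ and $\beta=\frac12$ near $B_1$.
This adds no topological entropy. Over $\Lambda$, the set $\{0,\frac12\}$ is
invariant and attracting, and it realizes the extension.

If the extension were not ergodic, $\mu_n$ would have two distinct ergodic lifts
to this set, both hyperbolic and of maximal entropy. The transverse heteroclinic
orbits between $O$ and typical points of $\mu_n$ visit $\mathbb D$ at
arbitrarily large positive and negative times. They therefore stay in
$\Lambda\times\mathbb D$, where $\beta$ is locally constant, and they lift to
transverse heteroclinic orbits. Each lift of $\mu_n$ is thus connected, in each
direction, to $O\times\{0\}$ or $O\times\{\frac12\}$. These two orbits are
homoclinically related, through the lifts of the orbit that passes once over
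$B_1$. So one homoclinic class would carry two measures of maximal entropy. This
contradicts \cite[Proposition~2.14]{SPR}.
\end{proof}

\end{document}
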